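\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ave}{Ave}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Complemented subspaces of $L_p$]{Complemented subspaces of $L_p$ without unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<p<\infty$, $p\neq2$, we construct a complemented subspace of $L_p$ which has no unconditional basis, and is not even isomorphic to a Banach lattice. The construction uses operators which are close to projections in the interior of an interpolation segment but not at its endpoint. It also shows that $L_p$ has a continuum of mutually non-isomorphic complemented subspaces. For $p>2$ all our examples are complemented in Rosenthal's space $X_p$.
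\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a classical theorem of R. Paley and J. Marcinkiewicz, the Haar system is an unconditional basis of $L_p$ for $1<p<\infty$. Every complemented subspace of $L_p$ has a Schauder basis \cite{JRZ}, and it is an old question whether this basis can be chosen unconditional (see \cite{AO,JO}). Our purpose is to give a negative answer for every $p\neq2$, and to determine how many complemented subspaces $L_p$ has.

Recall that, apart from Hilbert spaces, the infinite dimensional complemented subspaces of $L_p$ are the separable $\mathcal L_p$ spaces \cite{LR}. Since they all have the local structure of $\ell_p$, no finite dimensional invariant can decide the question. For $p>2$ the smallest examples are $\ell_2$, $\ell_p$, $\ell_p\oplus\ell_2$ and the space $X_p$ of H. P. Rosenthal \cite{Ro}. The first three are the only infinite dimensional complemented subspaces of $\ell_p\oplus\ell_2$ \cite{EW}. W. B. Johnson and E. Odell \cite{JO} proved that an $\mathcal L_p$ subspace of $\ell_p\oplus\ell_2$ \emph{with an unconditional basis} is isomorphic to $\ell_p$, $\ell_p\oplus\ell_2$ or $X_p$. Without this hypothesis, the classification of the complemented subspaces of $X_p$ was left open, and was further studied by D. Alspach \cite{Al}. In Theorem \ref{t:main} we exhibit complemented subspaces of $X_p$ which are not isomorphic to any Banach lattice.

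A second problem concerns the number of complemented subspaces of $L_p$ up to isomorphism. G. Schechtman \cite{Sc} found infinitely many, and J. Bourgain, Rosenthal and Schechtman \cite{BRS} found $\aleph_1$. Whether there is a continuum of them remained open, even after the closed ideals of operators on $L_p$ had been counted \cite{JS}. Corollary \ref{c:continuum} gives a positive answer.

Our examples also bear on the more general questions of whether having an unconditional basis, or being isomorphic to a Banach lattice, passes to complemented subspaces. For lattices, a non-separable counterexample was given in \cite{HMST}. We also recall an announcement by A. Acuaviva (2026) of a counterexample to both questions inside an $\ell_2$-sum of spaces $\ell_{p_j}^{N_j}$ with $p_j\to2$, based on a local obstruction. We have not been able to consult that work and do not use it, but we claim no priority for the two general statements.

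Our starting point is the work of F. L. Hern\'andez, E. M. Semenov and P. Tradacete \cite{HST}. They combine Krasnoselskii's interpolation theorem \cite{Kr} with the splitting of a sequence into an equi-integrable part and a disjoint part. Inside the region where an operator is bounded, smallness spreads by interpolation. On the boundary of this region it may fail, and the failure is carried by disjoint functions (see \cite[Theorems 9 and 13]{HST}). We apply this principle to the defect $A^2-A$ of an operator $A$ which is bounded on $L_p$ and is close, on $L_2$, to a projection whose range is equi-integrable. For $2<r<p$, interpolation makes $A$ close to a projection on $L_r$, and the associated complemented subspace is just $\ell_r\oplus\ell_2$. At the endpoint $p$ we arrange that the disjoint peaks can be removed from each single function in the range, but not by any linear procedure. The result is a complemented subspace of $L_p$ which is a non-trivial twisted sum of a subspace of $\ell_p$ and a Hilbert space. An unconditional basis would force such a sum to split.

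Section \ref{s:prelim} collects the known results that we use. The operators $A$ are built in Section \ref{s:almost}. In Section \ref{s:spaces} we define the spaces and prove that they have no lattice structure, and in Section \ref{s:number} we distinguish a continuum of them. Section \ref{s:interp} describes what happens at the intermediate exponents.

\section{Preliminaries}\label{s:prelim}

Scalars are real, $L_p=L_p[0,1]$, and $2<p<\infty$ is fixed unless otherwise stated. We write $[n]=\{1,\dots,n\}$, $\Ave$ for the uniform average over a finite set, and $|\cdot|$ for the norm of a finite dimensional Hilbert space. Tensor products of Hilbert spaces carry the Hilbert norm. A Banach space $X$ is a \emph{retract} of $Y$ if there are operators $i:X\to Y$ and $r:Y\to X$ with $ri=I$. This means that $X$ is isomorphic to a complemented subspace of $Y$.

The following is proved in \cite{Ro}, in terms of the weights $w_n=\nu(\{n\})^{\frac12-\frac1p}$.

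\begin{theorem}\label{t:Rosenthal}
Let $\nu$ be a measure on $\mathbb N$ with $0<\nu(\{n\})\leq1$ for all $n$. Suppose that, for every $\delta>0$, the atoms of mass less than $\delta$ have infinite total mass. Then, up to isomorphism, the space $X_p=L_p(\nu)\cap L_2(\nu)$ does not depend on $\nu$, and it is a retract of $L_p$.
\end{theorem}

We will need B. Maurey's extension theorem \cite{Ma}.

\begin{theorem}\label{t:Maurey}
If $X$ has type 2, there is $C$ such that every operator $S$ from a subspace of $X$ into a Hilbert space has an extension to $X$ of norm at most $C\|S\|$.
\end{theorem}

By Pitt's theorem, every operator from a closed subspace of $\ell_p$ into $\ell_2$ is compact \cite[Theorem 2.1.4]{AK}. We also use two facts about Banach lattices from \cite[Section 1.b]{LT2}. A separable order continuous lattice can be represented as a K\"othe function space over a probability space, all of whose functionals are integrals. A lattice in which $\|\sum x_l\|$ is uniformly equivalent to $(\sum\|x_l\|^2)^{1/2}$ for disjoint vectors is isomorphic to a Hilbert space.

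Let $\Omega$ be a finite probability space without null points, and let $K_\omega$, $\omega\in\Omega$, be finite dimensional Hilbert spaces. We call \emph{block} the space $F$ of all functions $f$ on $\Omega$ with $f(\omega)\in K_\omega$, equipped with the norms
$$
\|f\|_s=\big(\mathbb E|f(\omega)|^s\big)^{1/s}.
$$
The corresponding operator norms are denoted by $\|\cdot\|_{s\to t}$. Given a sequence $(F_m)$ of blocks, let $Z_p$ and $Z$ be the spaces of sequences $f=(f_m)$, $f_m\in F_m$, defined by the norms
$$
\|f\|_{Z_p}=\Big(\sum_m\|f_m\|_p^p\Big)^{1/p},\qquad
\|f\|_Z=\max\Big\{\|f\|_{Z_p},\Big(\sum_m\|f_m\|_2^2\Big)^{1/2}\Big\}.
$$

\begin{lemma}\label{l:blocks}
$Z_p$ is a retract of $\ell_p$, and $Z\oplus Z_p$ is a retract of $X_p$.
\end{lemma}

\begin{proof}
For a given block, regard all the $K_\omega$ as subspaces of some $\ell_2^d$, and put $\Omega'=\Omega\times\{-1,1\}^d$. Let $if(\omega,t)=\langle f(\omega),t\rangle$. For a scalar function $\phi$ on $\Omega'$, let $r\phi(\omega)$ be the orthogonal projection of $\Ave_t\phi(\omega,t)t$ onto $K_\omega$. Then $ri=I$, and both maps are contractions for the $L_2$ norms. The inequalities of Khintchine and Bessel give $\|i\|_{p\to p}\leq\sqrt p$ and $\|r\|_{p\to p}\leq1$.

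Let $\nu$ be the measure on the disjoint union of the spaces $\Omega'_m$. It follows that $Z_p$ is a retract of $L_p(\nu)\cong\ell_p$ and that $Z$ is a retract of $L_p(\nu)\cap L_2(\nu)$. The space $\ell_p$ is also such an intersection, for an atomic probability measure. Taking the union of the two measure spaces and adding further atoms, we obtain a measure as in Theorem \ref{t:Rosenthal}.
\end{proof}

For other standard notions we refer to \cite{AK,LT2}.

\section{Operators which are almost projections}\label{s:almost}

The whole construction rests on the next finite dimensional statement.

\begin{theorem}\label{t:block}
Let $\varepsilon>0$ and $N\in\mathbb N$. There exist a block $F$, a subspace $H\subset F$ with $\dim H\geq N$, and an operator $A$ on $F$ with the following properties, where $E$ is the orthogonal projection of $(F,\|\cdot\|_2)$ onto $H$.
\begin{enumerate}
\item[(a)] $EA=AE=E$, $\|A-E\|_{2\to2}\leq\varepsilon$ and $\|A\|_{p\to p}\leq C_0:=e^{222}$.
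\item[(b)] For every subspace $G\subset H$ with $\dim G\leq N$ there is a linear map $u:G\to F$ such that $\|uh\|_p\leq4\|h\|_2$ and $\|uh-h\|_2\leq\varepsilon\|h\|_2$ for $h\in G$.
\item[(c)] Every linear map $u:H\to F$ satisfies $|\tr(Eu)|\leq\varepsilon\|u\|_{2\to p}\dim H$.
\end{enumerate}
\end{theorem}

The functions in $H$ will have peaks at many different heights, and $A$ will be a tensor power of an operator which shifts these heights by one step. The tensor power hides the peaks from linear maps. To keep it bounded, the norm of each factor must be very close to one, as in the tensorization of hypercontractive inequalities (cf. \cite{Be}). Two lemmas are needed for this.

The first one is an uncertainty relation for random orthogonal decompositions. Estimates of this kind are known in quantum information theory \cite{Ad,FHS}, and we prove the version that we use. An operator $\Pi$ on $H_0$ acts on $H_0\otimes K$ as $\Pi\otimes I$.

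\begin{lemma}\label{l:random}
Let $n,L\in\mathbb N$. There exist a finite dimensional Hilbert space $H_0$ and, for each $c\in[n]$, non-zero orthogonal projections $(\Pi_{c,x})_{x\in[L]}$ on $H_0$ with sum $I$, such that the following holds. For every finite dimensional Hilbert space $K$ and every unit vector $w\in H_0\otimes K$ there are $e_1,\dots,e_n\in H_0\otimes K$ with
$$
|\Pi_{c,x}e_c|=L^{-1/2}\quad\text{for all }c,x,\qquad\text{and}\qquad\sum_{c=1}^n|w-e_c|^2\leq74.
$$
\end{lemma}

\begin{proof}
Let $D$ be a multiple of $L$, and split $H_0=\ell_2^D$ into $L$ coordinate subspaces of equal dimension. For each $c$, conjugate the corresponding projections by an independent Haar distributed orthogonal matrix to obtain $(\Pi_{c,x})_x$. For $b=(b_{c,x})\in[-1,1]^{nL}$ put
$$
\sigma(b)=\sum_c\Ave_x b_{c,x}^2,\qquad
B_c=\sum_x\big(b_{c,x}-\Ave_{x'}b_{c,x'}\big)\Pi_{c,x},\qquad B(b)=\sum_cB_c.
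$$

Fix $b$ and a unit vector $v\in H_0$. The eigenvalues $t_1,\dots,t_D$ of $B_c$ satisfy $|t_i|\leq2$, $\sum t_i=0$ and $\sum t_i^2\leq D\Ave_xb_{c,x}^2$. The variable $\langle B_cv,v\rangle$ is distributed as $|g|^{-2}\sum t_ig_i^2$, where $g$ is a standard Gaussian vector. Since $|g|$ is independent of $g/|g|$ and $\mathbb E|g|^2=D$, Jensen's inequality gives
$$
\mathbb E\,e^{\pm\frac D8\langle B_cv,v\rangle}\leq\mathbb E\,e^{\pm\frac18\sum t_ig_i^2}
=\prod_i\Big(1\mp\frac{t_i}4\Big)^{-1/2}\leq\exp\Big(\frac D{32}\Ave_xb_{c,x}^2\Big).
$$
Here we used that $-\log(1-t)\leq t+t^2$ for $|t|\leq\frac12$. By independence and Markov's inequality,
$$
\mathbb P\Big(|\langle B(b)v,v\rangle|>\frac{\sigma(b)}4+18\Big)\leq2e^{-9D/4}.
$$

The unit sphere has a $\frac14$-net of at most $9^D$ points, and the norm of a symmetric operator $B$ is at most twice the maximum of $|\langle Bv,v\rangle|$ on this net. As $9<e^{9/4}$, the inequality $\|B(b)\|\leq\sigma(b)/2+36$ holds with probability tending to one as $D\to\infty$. Both sides are Lipschitz in $b$, with constants independent of $D$. Using a fixed finite net of $[-1,1]^{nL}$, we can therefore choose $D$ and the projections so that
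\begin{equation}\label{eq:B}
\|B(b)\|\leq\frac{\sigma(b)}2+37\qquad\text{for all }b\in[-1,1]^{nL}.
\end{equation}

Given $w$, let $r_{c,x}=L^{1/2}|\Pi_{c,x}w|$. Define $e_c$ by rescaling each component $\Pi_{c,x}w$ to have norm $L^{-1/2}$, choosing any direction in the range of $\Pi_{c,x}$ if the component vanishes. Then
$$
S:=\sum_c|w-e_c|^2=\sum_c\Ave_x(r_{c,x}-1)^2.
$$
For $b_{c,x}=\min\{r_{c,x}-1,1\}$ we have $b_{c,x}^2\leq(r_{c,x}-1)^2\leq b_{c,x}(r_{c,x}^2-1)$. Hence $\sigma(b)\leq S\leq\langle B(b)w,w\rangle$, and \eqref{eq:B} yields $S\leq S/2+37$.
\end{proof}

For a unit vector $e$ of a Hilbert space, let
$$
\ell_e(v)=p\langle v,e\rangle-(p-1),\qquad\beta(e,v)=|v|^p-\ell_e(v).
$$
Thus $\ell_e$ is the affine function tangent to $|\cdot|^p$ at $e$. With $\varphi(r)=r^p-1-\frac p2(r^2-1)\geq0$, we have
\begin{equation}\label{eq:beta}
\beta(e,v)=\varphi(|v|)+\frac p2|v-e|^2.
\end{equation}

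\begin{lemma}\label{l:convex}
For every $\eta>0$ the following holds for all sufficiently large integers $R$. Let $(\Pi_x)_{x\in[R]}$ be orthogonal projections with sum $I$ on a Hilbert space, and write $v_x=R^{1/2}\Pi_xv$. If $|e_x|=1$ for all $x$, then for every $v$
$$
R^{1-p/2}\Ave_x\beta(e_x,v_x)\leq(1+\eta)\,\beta(e,v).
$$
\end{lemma}

\begin{proof}
Fix $M\geq\max\{2,8p/\eta\}$. There is $C_M$ with $\varphi(r)\leq C_M(r-1)^2$ for $0\leq r\leq M$, while $\varphi(r)\leq r^p$ for $r>M$. Put $\beta=\beta(e,v)$, $r_x=|v_x|$, and
$$
a=\frac1R\sum_{r_x>M}r_x^2,\qquad b=\frac1R\sum_{r_x\leq M}r_x^2.
$$
By \eqref{eq:beta},
$$
\Ave_x(r_x-1)^2\leq\Ave_x|v_x-e_x|^2=|v-e|^2\leq\beta.
$$
In particular $a\leq4\beta$. Since $R^{-p/2}\sum_{r_x>M}r_x^p\leq a^{p/2}$, formula \eqref{eq:beta} also gives
$$
R^{1-p/2}\Ave_x\beta(e_x,v_x)\leq a^{p/2}+R^{1-p/2}\Big(C_M+\frac p2\Big)\beta.
$$
Now $|v|^2=a+b$ and $\langle v,e\rangle\leq\Ave_xr_x\leq\sqrt b+a/M$. Therefore
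$$
\beta\geq a^{p/2}+\big(b^{p/2}-p\sqrt b+p-1\big)-\frac{pa}M\geq a^{p/2}-\frac{4p}M\beta.
$$
So $a^{p/2}\leq(1+\eta/2)\beta$, and it suffices that $R^{1-p/2}(C_M+p/2)\leq\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:block}]
We proceed in five steps.
\medskip

(1) \emph{The parameters.} Choose $k\geq4$ with $(128/k)^{1/p}\leq\varepsilon$. Next choose $R\geq2$ so large that Lemma \ref{l:convex} holds with $\eta=1/k$, and that $\theta=R^{1-p/2}$ satisfies
\begin{equation}\label{eq:theta}
\theta\leq\frac1k,\qquad2\big(74\cdot5^N\theta\big)^{1/2}\leq\varepsilon.
\end{equation}
Let $\lambda_0=\frac14$, $\lambda_j=1-\frac2k$ for $1\leq j<k$, and $\lambda_k=0$. Define a probability $(\pi_j)_{j=0}^k$ by
$$
\pi_{j+1}=\lambda_j\theta\,\pi_j,
$$
so that $\pi_{k+1}=0$. Summing over $j$ gives $1-\pi_0\leq\theta\leq\frac14$. Since $(1-\frac2k)^k\geq\frac1{16}$, we have $\sum_j\pi_j\theta^{-j}>k/128$.

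Let $j_1,j_2,\dots$ be independent with law $(\pi_j)$, and put $W_n=\frac1n\sum_{i\leq n}\theta^{-j_i}\geq1$. By the law of large numbers and bounded convergence, we can fix $n\geq N$ such that
\begin{equation}\label{eq:LLN}
\big(\mathbb E\,W_n^{-1/(p-1)}\big)^{(p-1)/p}\leq(128/k)^{1/p}\leq\varepsilon.
\end{equation}
\medskip

(2) \emph{The block.} Apply Lemma \ref{l:random} with $L=R^k$, indexing the projections by the words $x\in[R]^k$. For a word $x$ of length $j$, $0\leq j\leq k$, let $\Pi_{c,x}$ be the sum of the $\Pi_{c,x'}$ over all $x'\in[R]^k$ which begin with $x$. Put $V_{c,x}=R^{j/2}\Pi_{c,x}$.

Let $Y=[n]\times\{0,\dots,k\}$, where $(c,j)$ has mass $\pi_j/n$. Let $\Omega_0$ be obtained by splitting each point $(c,j)$ into $R^j$ points $(c,x)$, $x\in[R]^j$, of equal mass. Thus each point of $\Omega=\Omega_0^n$ lies over a point of $Y^n$. On $H=H_0^{\otimes n}$ consider the operators
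$$
V_\omega=V_{\omega_1}\otimes\dots\otimes V_{\omega_n},\qquad\omega\in\Omega.
$$
Let $K_\omega$ be the range of $V_\omega$, and let $F$ be the corresponding block.

For each $y\in Y^n$, the spaces $K_\omega$ with $\omega$ over $y$ form an orthogonal decomposition of $H$. Hence the formula $f(\omega)=V_\omega g(y)$ identifies $F$ with the space of all functions $g:Y^n\to H$. Under this identification,
$$
\|g\|_2^2=\mathbb E|g(y)|^2,\qquad\|g\|_p^p=\mathbb E\|g(y)\|_y^p,\qquad\text{where }\ \|v\|_y^p=\Ave_{\omega\text{ over }y}|V_\omega v|^p.
$$
By Jensen's inequality, $\|v\|_y$ is a non-decreasing function of each of the lengths $j_i$ in $y=((c_i,j_i))_{i\leq n}$. We identify $H$ with the constant functions $g$. Then $Eg=\mathbb Eg(y)$ and $\dim H\geq2^n\geq N$.
\medskip

(3) \emph{Proof of} (a). For a vector-valued function $g$ on $Y$, define
$$
Tg(c,j)=g(c,j-1)\quad(1\leq j\leq k),\qquad Tg(c,0)=w,
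$$
where
\begin{equation}\label{eq:w}
w=\frac1{\pi_0}\sum_{j=0}^k(\pi_j-\pi_{j+1})\Ave_cg(c,j).
\end{equation}
Note that $w$ is a convex combination of the values of $g$. The operator $T$ fixes the constants and preserves the mean. If $g$ has mean zero, then $|\pi_0w|=|\sum_j\pi_{j+1}\Ave_cg(c,j)|\leq\theta\|g\|_2$, and so
$$
\|Tg\|_2^2\leq\pi_0|w|^2+\theta\|g\|_2^2\leq2\theta\|g\|_2^2.
$$

Let $A=T_1\cdots T_n$, where $T_i$ is $T$ acting in the $i$-th variable of a function $g:Y^n\to H$. Decompose each factor $L_2(Y)$ into the constants and the functions of mean zero. This shows that $EA=AE=E$ and $\|A-E\|_{2\to2}\leq\sqrt{2\theta}\leq\varepsilon$.

We turn to the norm in $L_p$. Let $K$ be a finite dimensional Hilbert space. For $v\in H_0\otimes K$ and $g:Y\to H_0\otimes K$, write
$$
\|v\|_{c,j}^p=\Ave_{x\in[R]^j}|V_{c,x}v|^p,\qquad\|g\|^p=\sum_j\pi_j\Ave_c\|g(c,j)\|_{c,j}^p.
$$
We claim that
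\begin{equation}\label{eq:claim}
\|Tg\|^p\leq\|g\|^p+\frac{111p}n|w|^p.
\end{equation}
By continuity and homogeneity we may assume $|w|=1$. Take $e_1,\dots,e_n$ from Lemma \ref{l:random}, and put $\delta_c=|w-e_c|$. We have $|V_{c,x}e_c|=1$ for words $x$ of every length. Fix $c$ and $v$, and let
$$
\Delta_j=\|v\|_{c,j}^p-\ell_{e_c}(v)=\Ave_{x\in[R]^j}\beta(V_{c,x}e_c,V_{c,x}v).
$$
By \eqref{eq:beta}, $\Delta_j\geq\frac p2|v-e_c|^2$. Lemma \ref{l:convex}, applied in the range of each $\Pi_{c,x}$ with $x\in[R]^j$, gives $\theta\Delta_{j+1}\leq(1+\frac1k)\Delta_j$ for $j<k$. Consequently
$$
\Delta_j-\lambda_j\theta\Delta_{j+1}\geq\kappa_j\Delta_j,\qquad\text{where }\kappa_0=\tfrac12\text{ and }\kappa_j=\tfrac1k\text{ for }1\leq j\leq k.
$$
Here and below, terms with the factor $\lambda_k=0$ are omitted. Since $\langle e_c,e_c-w\rangle\geq0$, we also have
$$
\ell_{e_c}(v)-\ell_w(v)=p\langle v,e_c-w\rangle\geq-p\,\delta_c|v-e_c|.
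$$
These estimates combine to give
\begin{align*}
\|v\|_{c,j}^p&-\lambda_j\theta\|v\|_{c,j+1}^p-(1-\lambda_j\theta)\ell_w(v)\\
&=\Delta_j-\lambda_j\theta\Delta_{j+1}+(1-\lambda_j\theta)\big(\ell_{e_c}(v)-\ell_w(v)\big)\\
&\geq\frac{p\kappa_j}2|v-e_c|^2-p\,\delta_c|v-e_c|\ \geq\ -\frac{p\,\delta_c^2}{2\kappa_j}.
\end{align*}

Now put $v=g(c,j)$, multiply by $\pi_j$, sum over $j$ and average over $c$. The first term gives $\|g\|^p$. The second gives $\|Tg\|^p-\pi_0$. As $\ell_w$ is affine, \eqref{eq:w} shows that the third gives $\pi_0\ell_w(w)=\pi_0$. Therefore
$$
\|g\|^p-\|Tg\|^p\geq-\frac p2\cdot\frac{74}n\big(2\pi_0+k(1-\pi_0)\big)\geq-\frac{111p}n,
$$
which proves \eqref{eq:claim}.

By \eqref{eq:w}, convexity and the inequality $|v|\leq\|v\|_{c,j}$, we have $|w|^p\leq\pi_0^{-1}\|g\|^p\leq2\|g\|^p$. Thus $\|Tg\|^p\leq(1+222p/n)\|g\|^p$. To estimate $T_i$, fix $\omega_l$ for all $l\neq i$, apply the operators $V_{\omega_l}$ in the corresponding tensor factors, and use this inequality with $K=H_0^{\otimes(n-1)}$. Averaging over the fixed variables gives $\|T_i\|_{p\to p}^p\leq1+222p/n$. Hence $\|A\|_{p\to p}\leq e^{222}$.
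\medskip

(4) \emph{Proof of} (b). Let $w\in H_0\otimes K$ be a unit vector, and let $e_c$ be as in Lemma \ref{l:random}. Then
$$
\Ave_{x\in[R]^j}|V_{c,x}w|\geq\Ave_{x\in[R]^j}\langle V_{c,x}w,V_{c,x}e_c\rangle=\langle w,e_c\rangle=1-\tfrac12|w-e_c|^2,
$$
and for $j=0$ the left-hand side equals one. So the mean of $|V_{c,x}w|$ over $\Omega_0$ is at least $1-37\theta/n$. Applying this in each variable in turn, we get $\mathbb E|V_\omega h|\geq(1-37\theta/n)^n\geq1-37\theta$ for every unit vector $h\in H$. As $\mathbb E|V_\omega h|^2=1$, it follows that
\begin{equation}\label{eq:flat}
\mathbb E\big(|V_\omega h|-1\big)^2\leq74\theta.
\end{equation}

Take a $\frac12$-net of the unit sphere of $G$ with at most $5^N$ points. Let $\Sigma$ be the set of those $\omega$ such that $|V_\omega h|>2$ for some $h$ in the net. By \eqref{eq:flat}, $\mathbb P(\Sigma)\leq74\cdot5^N\theta$. For $\omega\notin\Sigma$ the restriction of $V_\omega$ to $G$ has norm at most $4$. Define $uh(\omega)=V_\omega h$ for $\omega\notin\Sigma$, and $uh(\omega)=0$ for $\omega\in\Sigma$. For a unit vector $h\in G$ we have $\|uh\|_p\leq4$, and by \eqref{eq:flat} and \eqref{eq:theta},
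$$
\|uh-h\|_2\leq(74\theta)^{1/2}+\mathbb P(\Sigma)^{1/2}\leq\varepsilon.
$$
\medskip

(5) \emph{Proof of} (c). We again view the elements of $F$ as functions on $Y^n$. Write $(uh)(y)=u_yh$, where $u_y$ is an operator on $H$, and put $\psi(y)=\tr(u_y)/\dim H$. Then $\tr(Eu)=\dim H\cdot\mathbb E\psi$.

For $\gamma\in[n]^n$, choose an orthonormal basis $\mathcal B_\gamma$ of $H$ each of whose vectors lies in the range of some $\Pi_{\gamma_1,x_1}\otimes\dots\otimes\Pi_{\gamma_n,x_n}$ with $x_i\in[R]^k$. Given $y=((c_i,j_i))_{i\leq n}$, let $y'$ be obtained by replacing $j_i$ by $0$ whenever $c_i\neq\gamma_i$. Put
$$
s=s(y,\gamma)=\sum_{i:\,c_i=\gamma_i}j_i.
$$
There are $R^s$ points $\omega$ over $y'$, and each $h\in\mathcal B_\gamma$ belongs to $K_\omega$ for one of them. Keeping only that point, we obtain
$$
\|u_yh\|_y^p\geq\|u_yh\|_{y'}^p\geq R^{-s}R^{sp/2}|\langle u_yh,h\rangle|^p=\theta^{-s}|\langle u_yh,h\rangle|^p.
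$$
Averaging over $h\in\mathcal B_\gamma$ and integrating in $y$, we find
$$
\|u\|_{2\to p}^p\geq\mathbb E\big(\theta^{-s(y,\gamma)}|\psi(y)|^p\big)\qquad\text{for every }\gamma.
$$
Moreover,
$$
\Ave_\gamma\theta^{-s(y,\gamma)}=\prod_{i=1}^n\Big(1+\frac{\theta^{-j_i}-1}n\Big)\geq\frac1n\sum_{i=1}^n\theta^{-j_i}=W_n.
$$
Hence $\mathbb E(W_n|\psi|^p)\leq\|u\|_{2\to p}^p$. H\"older's inequality and \eqref{eq:LLN} now give $|\mathbb E\psi|\leq\varepsilon\|u\|_{2\to p}$.
\end{proof}

\section{Complemented subspaces without lattice structure}\label{s:spaces}

For $m=1,2,\dots$, choose $F_m$, $H_m$, $E_m$ and $A_m$ inductively by Theorem \ref{t:block}, with
$$
\varepsilon=2^{-m},\qquad N=m\Big(1+\sum_{l<m}\dim H_l\Big).
$$
The spaces $H_m$ always carry the norm $\|\cdot\|_2$. Given an infinite set $M\subset\mathbb N$, let $X(M)$ be the Banach space of all sequences $f=(f_m)_{m\in M}$, $f_m\in F_m$, such that
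$$
\|f\|=\max\Big\{\Big(\sum_{m\in M}\|f_m\|_p^p\Big)^{1/p},\Big(\sum_{m\in M}\|E_mf_m\|_2^2\Big)^{1/2}\Big\}<\infty.
$$
Let $H(M)$ be the Hilbert space $(\sum_{m\in M}H_m)_2$. Define $Q:X(M)\to H(M)$ by $Qf=(E_mf_m)$.

\begin{theorem}\label{t:main}
The space $X(M)$ is isomorphic to a complemented subspace of $X_p$, and hence of $L_p$. It has no unconditional basis, and it is not isomorphic to a Banach lattice.
\end{theorem}

We first record the properties of $Q$.

\begin{lemma}\label{l:Q}
The space $X(M)$ is reflexive and has type 2. Moreover:
\begin{enumerate}
\item[(i)] $Q$ is surjective.
\item[(ii)] Every operator from $\ker Q$ into $\ell_2$ is compact.
\item[(iii)] $Q$ has no bounded linear right inverse.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_p$ correspond to the blocks $(F_m)_{m\in M}$. Then $X(M)$ embeds into $Z_p\oplus\ell_2$, and $\ker Q$ is a subspace of $Z_p$. By Lemma \ref{l:blocks}, $Z_p$ embeds into $\ell_p$. This gives the first assertion and, by Pitt's theorem, (ii).

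By Theorem \ref{t:block}(b), for each $h\in H_m$ there is $f\in F_m$ with $\|f\|_p\leq4\|h\|_2$ and $\|h-E_mf\|_2\leq\frac12\|h\|_2$. Iterating, we find $f$ with
\begin{equation}\label{eq:onto}
E_mf=h,\qquad\|f\|_p\leq8\|h\|_2.
\end{equation}
Since $p>2$, every $h\in H(M)$ therefore has a preimage under $Q$ of norm at most $8\|h\|$. This proves (i).

Finally, suppose that $u$ is a bounded linear right inverse of $Q$. Restricting it to $H_m$ and taking the $m$-th coordinate, we obtain $u_m:H_m\to F_m$ with $E_mu_m=I$. Theorem \ref{t:block}(c) gives $\|u\|\geq2^m$ for every $m\in M$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $X=X(M)$. We treat the three assertions in order.
\medskip

(1) \emph{Complementation.} Let $Z$ and $Z_p$ correspond to $(F_m)_{m\in M}$. Define $i:X\to Z\oplus Z_p$ and $r:Z\oplus Z_p\to X$ by
$$
if=\big((A_mf_m),(f_m)\big),\qquad r(f,g)=(f_m+g_m-A_mg_m).
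$$
Clearly $ri=I$. Both maps are bounded for the $\ell_p$-sums of the norms $\|\cdot\|_p$, because $\|A_m\|_{p\to p}\leq C_0$. For the remaining part of the norms, observe that
$$
\sum_m\|A_mf_m\|_2^2\leq\sum_m\big(\|E_mf_m\|_2^2+4^{-m}\|f_m\|_2^2\big)\leq2\|f\|^2,
$$
and that $E_m(f_m+g_m-A_mg_m)=E_mf_m$. Thus $X$ is a retract of $Z\oplus Z_p$, and Lemma \ref{l:blocks} applies.
\medskip

(2) \emph{Unconditional bases.} Suppose that $X$ has an unconditional basis $(e_i)$. After renorming, we may assume that it is normalized and 1-unconditional. Denote its coordinate projections by $P_B$, $B\subset\mathbb N$. Let $\Lambda$ be such that every $h\in H(M)$ has a preimage under $Q$ of norm at most $\Lambda\|h\|$. Put
$$
t=\frac1{4\Lambda},\qquad J=\{i:\|Qe_i\|<t\}.
$$
We claim that $\|QP_{J'}\|\leq t$ for some cofinite subset $J'$ of $J$.

Otherwise, by taking minimal sets, we can find pairwise disjoint finite sets $B_l\subset J$, $l\in\mathbb N$, such that $t_l=\|QP_{B_l}\|$ satisfies $t<t_l\leq2t$. Choose unit vectors $x_l\in P_{B_l}X$ and $h_l\in H(M)$ with $Qx_l=t_lh_l$. Let $\phi_l(x)=\langle QP_{B_l}x,h_l\rangle$, so that $\phi_l(x_l)=\|\phi_l\|=t_l$. If $(\epsilon_l)$ are independent random signs and $(b_l)$ is finitely supported, then
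$$
\sum_lb_l\phi_l(x)=\mathbb E\Big\langle Q\sum_l\epsilon_lP_{B_l}x,\sum_l\epsilon_lb_lh_l\Big\rangle\leq\|Q\|\,\|x\|\Big(\sum_lb_l^2\Big)^{1/2}.
$$
So $x\mapsto(\phi_l(x))$ is a bounded operator from $X$ into $\ell_2$. By Lemma \ref{l:Q}(ii), the restrictions of $\phi_l$ to $\ker Q$ tend to zero in norm.

On the other hand, choose $z_l$ with $Qz_l=Qx_l$ and $\|z_l\|\leq\Lambda t_l\leq\frac12$. Then $(x_l-z_l)$ is a bounded sequence in $\ker Q$, and $\phi_l(x_l-z_l)\geq t_l/2>t/2$. This contradiction proves the claim.

Let $X_0=[e_i:i\notin J']$. All but finitely many of these basis vectors satisfy $\|Qe_i\|\geq t$. For finitely supported scalars we have
$$
\sum_ia_i^2\|Qe_i\|^2=\mathbb E\Big\|Q\sum_i\epsilon_ia_ie_i\Big\|^2\leq\|Q\|^2\Big\|\sum_ia_ie_i\Big\|^2.
$$
Together with type 2, this shows that $X_0$ is isomorphic to a Hilbert space. If $Qx=h$ and $\|x\|\leq\Lambda\|h\|$, then $x_0=x-P_{J'}x\in X_0$ satisfies
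$$
\|x_0\|\leq\Lambda\|h\|,\qquad\|h-Qx_0\|\leq\tfrac14\|h\|.
$$
By iteration, $Q$ maps $X_0$ onto $H(M)$. A surjection defined on a Hilbert space has a bounded linear right inverse, and this contradicts Lemma \ref{l:Q}(iii).
\medskip

(3) \emph{Lattice structures.} Suppose that $X$, with an equivalent norm, is a Banach lattice. Being reflexive, it is order continuous. So it is the direct sum of an atomic band $X_a$ and an atomless band $X_c$, and the atoms form an unconditional basis of $X_a$. By (2), we reach a contradiction once we show that $X_c$ is isomorphic to a Hilbert space.

Fix $C$ such that $\|x\|\leq C(\|x\|_{Z_p}+\|Qx\|)$ for all $x\in X$. Represent $X_c$ as a K\"othe function space over an atomless probability space, and let $(r_i)$ be a Rademacher sequence on that space. For $x\in X_c$, the sequence $(xr_i)$ is weakly null. As $Z_p$ embeds into $\ell_p$, there are a subsequence $(x_i)$ and a constant $C'$ such that $\|\sum_{i\leq n}\pm x_i\|_{Z_p}\leq C'n^{1/p}$ for all $n$ and all signs. Khintchine's inequality, applied pointwise, gives
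$$
\sqrt{n/2}\,\|x\|\leq\mathbb E\Big\|\sum_{i\leq n}\epsilon_ix_i\Big\|\leq C\Big(C'n^{1/p}+\sqrt n\,\sup_i\|Qx_i\|\Big).
$$
Letting $n\to\infty$, we see that for each $x\in X_c$ there is $x'\in X_c$, with the same modulus as $x$, such that $\|Qx'\|\geq\|x\|/(2C)$.

Hence, for disjoint $z_1,\dots,z_n\in X_c$,
$$
\|Q\|^2\Big\|\sum_lz_l\Big\|^2=\|Q\|^2\,\mathbb E\Big\|\sum_l\epsilon_lz_l'\Big\|^2\geq\sum_l\|Qz_l'\|^2\geq\frac1{4C^2}\sum_l\|z_l\|^2.
$$
Type 2 provides the reverse estimate, so $X_c$ is isomorphic to a Hilbert space.
\end{proof}

In particular, $X(M)$ is a complemented subspace of $X_p$ which is not isomorphic to any of $\ell_2$, $\ell_p$, $\ell_p\oplus\ell_2$ and $X_p$.

\section{The number of complemented subspaces}\label{s:number}

So far, part (b) of Theorem \ref{t:block} has been used only for one-dimensional subspaces. Its full strength shows that a given block cannot be imitated by the later ones.

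\begin{theorem}\label{t:distinct}
Let $M,M'\subset\mathbb N$ be infinite. If $X(M)$ is a retract of $X(M')$, then $M\setminus M'$ is finite.
\end{theorem}

The proof uses the following description of the operators into a Hilbert space.

\begin{lemma}\label{l:factor}
Every operator $S:X(M)\to\ell_2$ can be written as $S=\widetilde SQ+K$, where $\widetilde S:H(M)\to\ell_2$ is bounded and $K$ is compact.
\end{lemma}

\begin{proof}
By Lemma \ref{l:Q}(ii), the restriction of $S$ to $\ker Q$ is compact. So it equals $\sum_jS_j$ for some finite rank operators with $\sum_j\|S_j\|<\infty$. Use Theorem \ref{t:Maurey} to extend each $S_j$ to $X(M)$ without enlarging its range, and let $K$ be the sum of the extensions. Then $K$ is compact and $S-K$ vanishes on $\ker Q$. Therefore $S-K$ factors through the surjection $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:distinct}]
Let $U:X(M)\to X(M')$ and $V:X(M')\to X(M)$ satisfy $VU=I$. Let $Q$ and $Q'$ be the surjections onto $H(M)$ and $H(M')$. By Lemma \ref{l:factor},
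$$
Q'U=\widetilde UQ+K_1,\qquad QV=\widetilde VQ'+K_2,
$$
with $K_1$ and $K_2$ compact. It follows that $(\widetilde V\widetilde U-I)Q$ is compact. As $Q$ is surjective, $K_3=\widetilde V\widetilde U-I$ is compact as well. Denote by $P_m$, $P_{<m}$ and $P_{>m}$ the coordinate projections of these Hilbert sums. By compactness, $\|P_mK_2\|\to0$ and $\|P_mK_3\|\to0$.

Suppose that $M\setminus M'$ is infinite, and let $m\in M\setminus M'$. For $l\in M'$ with $l>m$, the subspace $P_l\widetilde U(H_m)$ of $H_l$ has dimension at most $\dim H_m$. Theorem \ref{t:block}(b) therefore provides a map $u_l$ from this subspace into $F_l$. Define $u':H_m\to X(M')$ by
$$
u'h=(u_lP_l\widetilde Uh)_{l\in M',\,l>m},
$$
the other coordinates being zero. Then
$$
\|u'\|\leq4\|\widetilde U\|,\qquad\big\|Q'u'-P_{>m}\widetilde U|_{H_m}\big\|\leq2^{-m}\|\widetilde U\|.
$$

Let $u:H_m\to F_m$ be the $m$-th coordinate of $Vu'$, so that $\|u\|_{2\to p}\leq4\|V\|\|\widetilde U\|$. Since $m\notin M'$, we have $P_{<m}+P_{>m}=I$ on $H(M')$. Thus, as operators on $H_m$,
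\begin{align*}
E_mu&=P_m\widetilde VQ'u'+P_mK_2u'\\
&=P_m\widetilde VP_{>m}\widetilde U+o(1)\\
&=I-P_m\widetilde VP_{<m}\widetilde U+o(1).
\end{align*}
Here $o(1)$ denotes operators whose norm tends to zero as $m\to\infty$ in $M\setminus M'$. The operator $P_m\widetilde VP_{<m}\widetilde U$ has norm at most $\|\widetilde V\|\|\widetilde U\|$, and its rank is at most $\sum_{l<m}\dim H_l\leq\dim H_m/m$. Therefore
$$
\frac{\tr(E_mu)}{\dim H_m}\longrightarrow1.
$$
By Theorem \ref{t:block}(c), however, this quotient is at most $2^{-m}\cdot4\|V\|\|\widetilde U\|$. This is a contradiction.
\end{proof}

\begin{corollary}\label{c:continuum}
Let $1<p<\infty$, $p\neq2$. There is a continuum of complemented subspaces of $L_p$, none of which is isomorphic to a complemented subspace of another. None of them has an unconditional basis or is isomorphic to a Banach lattice. In particular, $L_p$ has exactly $2^{\aleph_0}$ complemented subspaces up to isomorphism.
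\end{corollary}

\begin{proof}
For $p>2$, let $M$ run through a continuum of infinite subsets of $\mathbb N$ with finite pairwise intersections, and apply Theorems \ref{t:main} and \ref{t:distinct}. For $p<2$, take the duals of the spaces obtained for the conjugate exponent. By reflexivity, they have the same properties. Finally, a separable space has at most $2^{\aleph_0}$ closed subspaces.
\end{proof}

\section{The intermediate exponents}\label{s:interp}

We end by showing that the phenomenon occurs only at the endpoint, in analogy with \cite[Theorem 9]{HST}. Keep the blocks constructed for the exponent $p$. Let $X^r(M)$ be defined as $X(M)$, with $r$ in place of $p$ in the formula for the norm.

\begin{proposition}\label{p:interior}
If $2<r<p$, then $\|A_m-E_m\|_{r\to r}\to0$, and $X^r(M)$ is isomorphic to $\ell_r\oplus\ell_2$.
\end{proposition}

\begin{proof}
Write $\frac1r=\frac{1-\tau}2+\frac\tau p$ with $0<\tau<1$. Since $A_m^j=E_m+(A_m-E_m)^j$ for $j\geq1$, we have
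$$
A_m-E_m=\sum_{j\geq1}(A_m^j-A_m^{j+1}).
$$
The $j$-th term has norm at most $2\cdot2^{-mj}$ for the exponent $2$, and at most $2C_0^{2j}$ for the exponent $p$. By the Riesz--Thorin theorem, allowing a factor $2$ for the real scalars,
$$
\|A_m-E_m\|_{r\to r}\leq4\sum_{j\geq1}\big(2^{-m(1-\tau)}C_0^{2\tau}\big)^j\longrightarrow0.
$$

In particular, $C=\sup_m\|E_m\|_{r\to r}$ is finite, and \eqref{eq:onto} gives $\|h\|_r\leq8C\|h\|_2$ for $h\in H_m$. Hence $X^r(M)$ is the direct sum of $H(M)$ and $(\sum_{m\in M}\ker E_m)_r$. The latter space is infinite dimensional and, by Lemma \ref{l:blocks} for the exponent $r$, is a retract of $\ell_r$. So it is isomorphic to $\ell_r$ \cite[Theorem 2.2.4]{AK}.
\end{proof}

This leaves the following question. If a projection is bounded on $L_s$ for every $1<s<\infty$, must its range in $L_p$ have an unconditional basis?

\end{document}
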